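# Delocalization of two-dimensional random band matrices for $W\ge C\sqrt{\log N}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all bulk eigenvectors of a two-dimensional Gaussian block band matrix of size $N$ and band width $W$ are delocalized as soon as $W\ge C\sqrt{\log N}$. Thus the localization length is at least $\exp(cW^2)$, as conjectured. The result holds for complex Hermitian and for real symmetric matrices. The best previous condition was $W\ge(\log N)^{1+\epsilon}$. For smaller exponents the entrywise local law, on which earlier proofs rest, is false. We use instead a resolvent flow whose covariance is steered by a matrix-valued feedback.

## 1. Introduction

Let $\Lambda=(\mathbb Z/L\mathbb Z)^2$ with $L\ge3$, and put $n=W^2$, $N=nL^2$. Fix $\lambda\in(0,1/4)$. Let $S_{aa}=1-4\lambda$, let $S_{ab}=\lambda$ for nearest neighbours, and let $S_{ab}=0$ otherwise. Let $H$ be a centred Gaussian Hermitian matrix on $\bigoplus_{a\in\Lambda}\mathbb C^n$, with independent entries up to symmetry. For $i$ in block $a$ and $j$ in block $b$ we assume one of the following.

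- **Complex case:** $\mathbb E|H_{ij}|^2=S_{ab}/n$, and $\mathbb EH_{ij}^2=0$ for $i\neq j$.
- **Real case:** $H$ is real and $\mathbb EH_{ij}^2=(1+\delta_{ij})S_{ab}/n$.

This is the Wegner orbital model. The complex case with $\lambda=1/5$ is the band matrix of [DYYY, LY]. We write $P_a$ for the projection onto block $a$.

The standard conjecture is that bulk eigenvectors are delocalized for $W\gg\sqrt{\log N}$, corresponding to a localization length exponential in $W^2$ [B, DYYY, LY]. Two results are known, both in the complex case.

- Dubova, Yang, Yau and Yin [DYYY], building on [YY], proved $\|\psi\|_\infty^2\le N^{-1+\tau}$ for $W\ge N^\epsilon$.
- Lai and Yang [LY] proved delocalization for $W\ge(\log N)^{1+\epsilon}$, which gives localization length at least $\exp(W^{1-\epsilon})$. They also proved that the entrywise local law **fails** for $(\log N)^{1/2}\le W\le(\log N)^{1-\epsilon}$.

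We prove delocalization in the whole conjectured range.

**Theorem 1.** *Fix $\lambda$ as above, $\kappa,\tau\in(0,1)$ and $p>0$. There is a constant $C_*$ such that, in both the complex and the real case, if*
$$W^2\ge C_*\log N,$$
*then the following hold with probability at least $1-N^{-p}$.*

*(i) For all $a\in\Lambda$, $|E|\le2-\kappa$ and $L^{-2}\le\eta\le1$,*
$$\|P_a\mathbf 1_{[E-\eta,E+\eta]}(H)P_a\|\le C_*\eta^{1-\tau}.$$

*(ii) Every normalized eigenvector $\psi$ with eigenvalue in $[-2+\kappa,2-\kappa]$ satisfies*
$$\max_a\|P_a\psi\|^2\le C_*L^{-2+2\tau},\qquad \|\psi\|_\infty^2\le C_*\frac{L^{2\tau}\log N}{N}.$$

In particular, $\|\psi\|_\infty^2\le N^{-1+o(1)}$ whenever $W/\sqrt{\log N}\to\infty$. For $L=\lfloor e^{cW^2}\rfloor$ with $c$ small and $W$ large, every set carrying half the mass of a bulk eigenvector has diameter at least $e^{c'W^2}$.

We do not address local eigenvalue statistics or upper bounds on the localization length. Scaling theory predicts that $e^{cW^2}$ is the true order in the real case, and a longer length in the complex case [EM]. In the smaller range treated in [LY], the sup-norm bound there is sharper than ours.

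**Idea of the proof.** The resolvent flow passes through about $\log N$ scales. Over that many scales the diagonal blocks of the imaginary part of the resolvent become badly conditioned, and their traces stop concentrating uniformly. However, a Gaussian block need not be revealed isotropically. We reveal it faster in the directions where the resolvent is large. The final matrix has exactly the right law, and in the associated moving frame these blocks stay bounded at all scales. It remains to show that errors in the diffusion constant do not accumulate. For this we view the two-point function as an electrical network, whose Laplacian satisfies an approximate Riccati equation.

Resolvent flows come from [vSW, DY, YY]. Tracking both operator and Hilbert–Schmidt norms of blocks, and stopping at $\eta=L^{-2}$ by using Haar invariance, appear in [LY]. The adaptive covariance is in the spirit of stochastic localization [E]. The network picture is Büttiker's [Bü], and its martingale analysis is inspired by [KS]. Lemma 3 is a martingale version of the PAC-Bayesian bound of [CG].

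Sections 2–7 treat the complex case. Section 8 gives the changes for the real case.

## 2. Preliminaries

Fix $E$ and $\eta$ as in (i). Put
$$m=\tfrac12\big(-E+i\sqrt{4-E^2}\big),\qquad y=\operatorname{Im}m.$$
Write $\langle X\rangle=n^{-1}\operatorname{Tr}X$. We denote blocks by $X_{ab}$ and write $X_{ab}^*=(X_{ab})^*$. Functions on $\Lambda$ are identified with block-scalar matrices. The inner product of real $\ell^2(\Lambda)$ is $(f,h)$.

We choose, in this order, a small $\theta$, a small $\nu_0$, a large $K$, and finally $C_*$. Set
$$r=K^{2/3},\qquad\delta=K^{-1/12}.$$
Constants $C,c$ depend only on $\lambda,\kappa,p$. Constants $C_0,c_0$ may also depend on $\nu_0$.

The symbol $o(1)$ denotes a deterministic bound that tends to zero when first $n/\log N\to\infty$ and $\eta\to0$, and then $K\to\infty$. It is uniform in $L$, $E$, sites and times. We may assume that $\eta$ is small, since otherwise (i) is trivial.

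"With high probability" (w.h.p.) means outside an event of probability $N^{-p'}$, with $p'$ large and fixed. Union bounds over polynomially many events are implicit.

### Weights

For $0\le t\le t_*:=\log(\nu_0/\eta)\le\log N$, put
$$\nu=\nu_t=\nu_0e^{-t},\qquad\mu=\nu-\eta.$$
Thus $\mu(t_*)=0$. Define the time-dependent kernels
$$x_{ab}=\sqrt\nu\,(1+|a-b|),\quad w=x^{-1/4}e^{-\sqrt x},\quad\hat w=\min(w,1),\quad k=(1+x^{-3/4})e^{-\sqrt x/4},$$
and
$$\Theta=(\nu+y^2(I-S))^{-1},\qquad\bar{\mathcal L}=\nu-\nu^2\Theta,\qquad\mathcal N(f)=\nu^2\sum_{a,b}k_{ab}(f_a-f_b)^2.$$
Note that $\partial_t\Theta=\nu\Theta^2$ and $\nu\sum_b\Theta_{ab}=1$. We often use
$$\nu\sum_bx_{ab}^{-\alpha}e^{-c\sqrt{x_{ab}}}\le C_{\alpha,c}\qquad(\alpha<2).\tag{2.1}$$

**Lemma 2.**

(a) *For $q\in\{\frac12,1\}$ and all $a,b,e$, we have $\nu\sum_c(w_{ac}w_{cb})^q(1+w_{ce})\le C\hat w_{ab}^q$.*

(b) *Each entry of $w$ increases with $t$, and $\int_0^tw(s)^qds\le Cw(t)^q$ for $q\ge\frac12$. Moreover*
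$$\int_0^t\min(w(s),\omega)\,ds\le\omega'w(t),$$
*where $\omega'\ge\omega$ depends only on $\omega$ and tends to $0$ with $\omega$.*

(c) *We have $0\le\Theta_{ab}\le Cw_{ab}$, $\ \mathcal N(f)\le C\nu\|f\|^2$, and $\mathcal N(f)\asymp(f,\bar{\mathcal L}f)$.*

*Proof.* (a) The bound by $C$ follows from Hölder's inequality and (2.1). If $x_{ac}\le x_{cb}$, then $x_{cb}\ge x_{ab}/2$ and $\sqrt{x_{ab}}\le\sqrt{x_{cb}}+\frac12\sqrt{x_{ac}}$. Hence
$$w_{ac}w_{cb}\le2w_{ab}\,x_{ac}^{-1/4}e^{-\sqrt{x_{ac}}/2},$$
and Hölder's inequality applies again. The other case is symmetric.

(b) We have $\partial_t\log w=\frac18+\frac14\sqrt x$, which gives the first two claims. If $w(t)\ge\sqrt\omega$, use $\min(w,\omega)\le\sqrt{\omega w}$ to bound the last integral by $C\omega^{1/4}w(t)$. Otherwise $x(t)$ is large, and the integral is at most $4w(t)/\sqrt{x(t)}$.

(c) The standard bound on the massive lattice Green function is $\Theta\le C(1+|\log x|)e^{-cx}$. It survives periodization because $\nu\ge L^{-2}$. By (2.1), the Fourier symbol of $\mathcal N$ at momentum $\mathbf p$ is at most $C\min(\nu,|\mathbf p|^2)$. The symbol of $\bar{\mathcal L}$ is comparable to this minimum. Conversely,
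$$(f,\bar{\mathcal L}f)=\tfrac12\nu^2\sum_{a,b}\Theta_{ab}(f_a-f_b)^2\le C\mathcal N(f).\qquad\square$$

When we bound a martingale on $[0,t]$ in terms of $w(t)$, we do so for $t$ in a grid of mesh $1/N$. The bound extends to all $t$, because $w$ changes by at most a factor $2$ between grid points.

### Martingale inequalities

Let $dY=\sum_iY_i\,d\mathsf b_i$, $Y(0)=0$, where the $\mathsf b_i$ are independent real Brownian motions and the matrices have size at most $N$. Scalars are included. The matrix Freedman inequality (cf. [T]) gives
$$\int\Big(\Big\|\sum_iY_iY_i^*\Big\|+\Big\|\sum_iY_i^*Y_i\Big\|\Big)dt\le v\ \text{ a.s.}\quad\Longrightarrow\quad\sup_t\|Y(t)\|\le C\sqrt{v\log N}\ \text{ w.h.p.}\tag{2.2}$$
Indeed, after Hermitian dilation, Itô's formula shows that $\operatorname{Tr}e^{sY}\exp(-\frac{s^2}2\int\|\sum_iY_i^2\|)$ is a supermartingale.

The next lemma avoids the factor $\log N$.

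**Lemma 3.** *Let $Y$ be a continuous $n\times n$ martingale starting at $0$. Let $q(u,u')$ be the total quadratic variation of $\operatorname{Re}u^*Yu'$. Let $z,z'$ be independent complex Gaussian vectors with covariance $(J/n)I$. Suppose that almost surely*
$$\mathbb E_{z,z'}\,q(u+z,u'+z')\le v\quad\text{for all unit vectors }u,u'.$$
*Then $\sup_t\|Y(t)\|^2\le6nv/J$ with probability at least $1-e^{-n/J}$.*

*Proof.* Let $q_t$ be the quadratic variation up to time $t$. The process
$$\mathbb E_{z,z'}\exp\big(s\operatorname{Re}z^*Y(t)z'-\tfrac12s^2q_t(z,z')\big)$$
is a nonnegative supermartingale starting at $1$. It stays below $e^{n/J}$ with the stated probability. Translating the law of $(z,z')$ by unit vectors $(u,u')$ costs relative entropy $2n/J$. The entropy inequality therefore gives, for all $t,u,u'$ simultaneously,
$$s\operatorname{Re}u^*Y(t)u'-\tfrac12s^2v\le3n/J.$$
Take $s=\sqrt{6n/(Jv)}$. $\square$

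## 3. The flow

Put $\beta=\mu(0)/y^2$. Let $H^0$ be the Gaussian band matrix with variance profile $S^0=S-\beta I$. We add the missing variance to the diagonal blocks continuously.

The state consists of a block-diagonal Hermitian matrix $V$, a block-diagonal invertible matrix $\Phi$, and $g\in\mathbb C^\Lambda$ with $\operatorname{Im}g>0$. Define
$$Z=\Phi(i\eta+\mu g)\Phi^*,\qquad M=(H^0+V-E-Z)^{-1},\qquad G=\Phi^*M\Phi.$$
At all times we require
$$g_a=\langle G_{aa}\rangle.\tag{3.1}$$
The noise still to be added to block $a$ has the law of $\sqrt\mu\,\Phi_a(\mathrm{GUE})\Phi_a^*$, and (3.1) says that $Z$ contains its self-energy. Set
$$R_a=\operatorname{Im}G_{aa},\quad\rho_a=\langle R_a\rangle,\quad\Gamma_a=\eta+\mu\rho_a,\quad T_{ab}=\langle G_{ab}G_{ab}^*\rangle,\quad T^+_{ab}=\langle G_{ab}G_{ba}\rangle.$$
Since $\operatorname{Im}G^{-1}=-\Gamma$, we have the Ward identity
$$\operatorname{Im}G=G\Gamma G^*=G^*\Gamma G.\tag{3.2}$$

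Define conductances and their Laplacian by
$$\gamma_{ab}=\Gamma_a\Gamma_bT_{ab},\qquad(\mathcal Lh)_a=\sum_b\gamma_{ab}(h_a-h_b).$$
Call a kernel *balanced* if its $a$-th row and $a$-th column have the same sum for every $a$. By (3.2), $\gamma$ is balanced, with sums $\Gamma_a\rho_a$.

We start from $V=0$ and $\Phi=y^{-1/2}I$. The following lemma concerns a fixed distance from the real axis and is proved in Section 7.

**Lemma 4.** *W.h.p. there is a solution $g$ of (3.1) at $t=0$, measurable in $H^0$, such that*
$$\rho_a=1+o(1),\quad\|G_{ab}\|^2\le C_0w_{ab},\quad|T_{ab}-\Theta_{ab}|\le o(1)w_{ab},\quad|T^+_{ab}|\le\tfrac\theta4w_{ab},$$
*and, for all $f,h$,*
$$|(f,(\mathcal L-\bar{\mathcal L})h)|\le o(1)\,\mathcal N(f)^{1/2}\mathcal N(h)^{1/2}.$$

Let $B_a$ be independent $n\times n$ matrices of independent complex Brownian motions of variance $t/n$. With $\chi(t)=\mathbf 1\{t\le t_*-1/\delta\}$, define the feedback
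$$D_a=\chi\frac\delta r\Big(R_a-\frac{\langle R_a^2\rangle}{\langle R_a\rangle}\Big),\qquad A_a=\frac\nu2+\mu D_a.$$
It satisfies $\langle D_aR_a\rangle=0$. The flow is
$$d\Phi_a=-\tfrac12\Phi_aD_a\,dt,\qquad dV_a=\Phi_a\,d\xi_a\,\Phi_a^*,\qquad d\xi_a=A_a^{1/2}dB_a+dB_a^*A_a^{1/2}.\tag{3.3}$$

Let $\mathfrak t$ be the first time at which one of the inequalities
$$|\rho_a-1|<\tfrac12,\quad\|R_a\|<r,\quad\|G_{ab}\|^2<Kw_{ab},\quad|T_{ab}-\Theta_{ab}|<\theta w_{ab},\quad|T^+_{ab}|<\theta w_{ab}\tag{3.4}$$
fails, or $t_*$ if none does. Put $\mathfrak t=0$ outside the event of Lemma 4. On that event, up to time $\mathfrak t$,
$$\|D_a\|\le\delta,\quad A_a\ge\tfrac\nu4,\quad\Gamma_a\asymp\nu,\quad T_{ab}\le Cw_{ab},\quad|((I-\mu T^+)^{-1}-I)_{ab}|\le\nu w_{ab}.\tag{3.5}$$
The last bound follows from the Neumann series and Lemma 2(a), since $\theta$ is small.

The Jacobian of (3.1) in $g$ is $I-\mu T^+$. By the implicit function theorem, $g$ is locally a smooth function of $(t,V,\Phi)$. Hence (3.3) has a local solution, and (3.4)–(3.5) allow it to be continued up to $\mathfrak t$. After $\mathfrak t$, continue only $V$ and $\Phi$, with $D=0$.

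**Lemma 5.** *The matrix $H^0+V(t_*)$ has the law of $H$.*

*Proof.* Let $X$ be deterministic, Hermitian and block diagonal, and put $\tilde X=\Phi^*X\Phi$. The martingale $\operatorname{Tr}XV$ has quadratic variation rate $2\langle A\tilde X^2\rangle$. By (3.3),
$$d\big(\mu\langle\tilde X^2\rangle\big)=-2\langle A\tilde X^2\rangle dt.$$
So $\exp(i\operatorname{Tr}XV-\frac12\mu\langle\tilde X^2\rangle)$ is a bounded martingale. Therefore
$$\mathbb E\big[e^{i\operatorname{Tr}XV(t_*)}\mid H^0\big]=e^{-\beta\langle X^2\rangle/2}.$$
Thus $V(t_*)$ is independent of $H^0$ and has independent GUE blocks with entry variance $\beta/n$. $\square$

**Proposition 6.** *W.h.p., (3.4) holds on all of $[0,t_*]$.*

*Proof of Theorem 1.* Realize $H$ as $H^0+V(t_*)$. At time $t_*$,
$$G^{-1}=\Phi^{-1}(H-E)(\Phi^*)^{-1}-i\eta.$$
By (3.2), $\|P_aG\|^2=\|R_a\|/\eta\le r/\eta$. By (3.3), $\|\Phi^{\pm1}\|^2\le Ce^{\delta t_*}\le C\eta^{-\delta}$. For a unit vector $\psi$ with $\|(H-E)\psi\|\le\eta$, the identity
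$$\Phi^*\psi=G\big(\Phi^{-1}(H-E)\psi-i\eta\Phi^*\psi\big)$$
gives $\|P_a\psi\|^2\le Cr\eta^{1-2\delta}$. Choose $K$ so large that $2\delta\le\tau$.

The coupling depends on $(E,\eta)$, but this conclusion concerns $H$ alone. A union bound over dyadic $\eta$ and an $L^{-2}$-grid of energies proves (i), and hence the first bound in (ii).

The spectrum is almost surely simple. The law of $H$ is invariant under conjugation by independent Haar unitaries $U_a$ on the blocks. Conditionally on $H$, concentration on the sphere gives w.h.p.
$$\|U_aP_a\psi\|_\infty^2\le C\frac{\log N}n\|P_a\psi\|^2$$
for all eigenvectors and all blocks. This proves the second bound. $\square$

To prove Proposition 6, we show that w.h.p. every inequality in (3.4) remains strict up to and including time $\mathfrak t$. **From now on $t\le\mathfrak t$, and all martingales are stopped at $\mathfrak t$.**

### The equation for $G$

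We have $d\xi\,X\,d\xi=\mathcal S[X]dt$, where $\mathcal S[X]$ is block diagonal with blocks
$$\mathcal S[X]_c=A_c\langle X_{cc}\rangle+\langle A_cX_{cc}\rangle.$$
The associated bilinear form on $n\times n$ matrices is
$$\mathfrak s_c(X,X')=\nu\langle X\rangle\langle X'\rangle+\mu\langle D_cX\rangle\langle X'\rangle+\mu\langle X\rangle\langle D_cX'\rangle.$$
The quadratic variation rates of $\langle X\,d\xi_c\rangle$ and $u^*d\xi_c\,u'$ are at most
$$C\nu n^{-2}\langle XX^*\rangle\quad\text{and}\quad C\nu n^{-1}\|u\|^2\|u'\|^2,\tag{3.6}$$
respectively.

Write $\varepsilon(t)=K^C(n^{-1}+\chi\eta/\nu)$, where $C$ may change from line to line. Since $\eta/\nu=e^{t-t_*}$ and $t_*\le\log N$,
$$\sup_t\varepsilon(t)+\int_0^{t_*}\varepsilon(t)\,dt\le K^C\Big(\frac{\log N}n+e^{-1/\delta}\Big)=o(1).\tag{3.7}$$

Define $\zeta$ by $d\zeta_a=dg_a+\langle D_aG_{aa}\rangle dt$, and let $\zeta^{\rm m}$ be its martingale part. Differentiating $Z$ gives
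$$d(V-Z)=\Phi\big(d\xi+\mathcal S[G]dt+i\eta D\,dt-\mu\,d\zeta\big)\Phi^*.\tag{3.8}$$

**Lemma 7.** *The drift of $\zeta_a$ is bounded by $\varepsilon(t)$, and*
$$d[\zeta_e,\bar\zeta_e]\le K^Cn^{-2}dt,\qquad\|d[\xi_c,\zeta_e]\|\le K^Cn^{-2}\nu w_{ce}\,dt.\tag{3.9}$$
*Moreover,*
$$dG=-\tfrac12(DG+GD)dt+dY+\mathcal F\,dt,\qquad dY=-G\,d\xi\,G+\mu G\,d\zeta^{\rm m}G,\tag{3.10}$$
*where $\|\mathcal F_{ab}\|\le\varepsilon(t)\hat w_{ab}^{1/2}$.*

*Proof.* In Itô's formula for $M$, the term $G\,d\xi\,G\,d\xi\,G$ cancels the contribution of $\mathcal S[G]$ in (3.8). Thus
$$\Phi^*dM\,\Phi=-G\,d\xi\,G+\mu G\,d\zeta\,G-i\eta GDG\,dt+\Omega\,dt,$$
where
$$\Omega\,dt=-\mu G\,d\xi\,G\,d\zeta\,G-\mu G\,d\zeta\,G\,d\xi\,G+\mu^2G\,d\zeta\,G\,d\zeta\,G.$$
By (3.1), $d\zeta_a=\langle P_a\Phi^*dM\,\Phi\rangle$. Hence
$$((I-\mu T^+)d\zeta)_a=-\sum_c\langle G_{ca}G_{ac}\,d\xi_c\rangle+\langle P_a(\Omega-i\eta GDG)\rangle dt.$$
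By (3.5) and Lemma 2(a), $d\zeta_e^{\rm m}=\sum_c\langle X^{ec}d\xi_c\rangle$ with $\|X^{ec}\|\le CKw_{ec}$. Together with (3.6) and
$$d[\xi_c,\zeta_e]=n^{-2}(A_cX^{ec}+X^{ec}A_c)dt,$$
this proves (3.9). Consequently,
$$\|\Omega_{ab}\|\le K^Cn^{-2}\nu^2\sum_{c,e}(w_{ac}w_{ce}w_{eb})^{1/2}(1+w_{ce})\le K^Cn^{-2}\hat w_{ab}^{1/2}.$$
Also $\eta\|(GDG)_{ab}\|\le\varepsilon(t)\hat w_{ab}^{1/2}$. The bounds on the drift of $\zeta$ and on $\mathcal F$ now follow from (3.5) and Lemma 2(a). $\square$

## 4. Local estimates

### Step 1. The traces

Since $\langle D_aR_a\rangle=0$, we have $d\rho_a=\operatorname{Im}d\zeta_a$. Lemmas 4 and 7, with (2.2) and (3.7), give w.h.p.
$$\rho_a=1+o(1),\qquad\Gamma_a=(1+o(1))\nu.\tag{4.1}$$

### Step 2. Operator norms of blocks

We apply Lemma 3 to $Y_{ab}$, with $1\le J\le K$. By (3.6) and (3.9), the averaged quadratic variation rate is at most
$$\frac{C\nu}n\sum_c\big(\|G_{ac}^*u\|^2+JT_{ac}\big)\big(\|G_{cb}u'\|^2+JT_{cb}\big)+K^Cn^{-2}\hat w_{ab}.\tag{4.2}$$
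The Ward identity gives $\nu\sum_c\|G_{ac}^*u\|^2\le Cr$. Lemma 2(a) gives $\nu\sum_cw_{cb}^2\|G_{ac}^*u\|^2\le CK$. Using either Lemma 2(a) directly or Cauchy–Schwarz with these two bounds, we get
$$\nu\sum_cw_{cb}\|G_{ac}^*u\|^2\le CK\min(w_{ab},\omega),\qquad\omega=(r/K)^{1/2}=K^{-1/6}.$$
The same bound holds for $\nu\sum_cw_{ac}\|G_{cb}u'\|^2$. Expanding the product shows that (4.2) is at most
$$\frac Cn\big(K^2\min(w_{ab},\omega)+J^2\hat w_{ab}\big).\tag{4.3}$$

Take $J=K\sqrt{\omega'}$, with $\omega'$ from Lemma 2(b). The integral of (4.3) over $[0,t]$ is at most $CK^2\omega'w_{ab}(t)/n$. Lemma 3 gives
$$\|Y_{ab}(t)\|^2\le CK\sqrt{\omega'}\,w_{ab}(t),$$
with failure probability at most $e^{-n/K}$. This holds w.h.p., since $n\ge C_*\log N$.

The drift in (3.10) contributes at most $(C\delta\sqrt K+o(1))w_{ab}(t)^{1/2}$. Including the initial value, we conclude that w.h.p.
$$\|G_{ab}\|^2\le o(1)Kw_{ab}.\tag{4.4}$$

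We also apply Lemma 3 on unit time intervals, with $J=K$. By (4.3), the increments of $Y_{aa}$ on such intervals are w.h.p. $O(\sqrt K)$. Since $D_a$ commutes with $R_a$,
$$R_a(t)=R_a(s)-\int_s^tD_aR_a+O\big(\sqrt K(1+t-s)\big)\tag{4.5}$$
in operator norm.

### Step 3. The feedback keeps $\|R_a\|<r$

This step is deterministic, given (4.5). Put $X=R_a/r$ and use the time variable $u=\delta t$. In this step only, let $x_1\ge\dots\ge x_n$ be the eigenvalues of $X$, and let $\bar x=\operatorname{Tr}X^2/\operatorname{Tr}X$. Then
$$\bar x\le x_1,\qquad\frac n{2r}\le\operatorname{Tr}X\le\frac{2n}r.$$

We have $\sqrt K/(\delta r)=K^{-1/12}$. On any $u$-interval of length at most one, (4.5) and Gronwall's lemma therefore show that $X$ is within $o(1)$ of the solution of
$$\tilde X'=-\chi\tilde X(\tilde X-\bar x(u))$$
with the same initial value. This equation preserves eigenvectors and the order of eigenvalues. By Weyl's inequality, for $u'\le u\le u'+1$,
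$$x_1(u)=x_1(u')-\int_{u'}^u\chi x_1(x_1-\bar x)+o(1).\tag{4.6}$$
Likewise, while $x_1\ge1/100$, each ratio $q=x_j/x_1$ satisfies
$$q(u)=q(u')+\int_{u'}^u\chi x_1q(1-q)+o(1).\tag{4.7}$$
Recall that $\chi=1$ except during the last unit of $u$-time.

Initially $x_1=o(1)$. Suppose that $x_1$ reaches $1$ at time $u_2$. Let $u_1$ be the last earlier time at which $x_1=1/100$. The drift in (4.6) is nonpositive, so $u_2>u_1+2$. On $[u_1,u_1+1]$ we thus have $\chi=1$ and $x_1=1/100+o(1)$. By (4.6), there is a time $u_0$ in this interval at which $\bar x=x_1-o(1)$.

Let $j$ be the number of eigenvalues that are at least $\frac34x_1$ at time $u_0$. Since $\bar x$ is the mean of the $x_i$ with weights $x_i/\operatorname{Tr}X$, these $j$ eigenvalues carry at least half the trace. Each is at most $1/50$, so $j\ge12n/r$.

We claim that $q=x_j/x_1$ stays above $1/2$ on $[u_0,u_2]$. Otherwise, let $u'$ be the last time at which $q=3/4$ before $q$ first reaches $1/2$. The drift in (4.7) is nonnegative, so the descent takes more than two time units. On $[u',u'+1]$ we then have $\chi=1$ and $q\in[\frac12,\frac34]$. But (4.7) now gives $q(u'+1)\ge\frac34+c-o(1)$, a contradiction.

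At time $u_2$ it follows that $\operatorname{Tr}X\ge j/2\ge6n/r$, which is impossible. Hence $\|R_a\|<r$.

### Step 4. The two-point functions

W.h.p., for all $s\le t$ and entrywise,
$$T(t)=T(s)+\int_s^t\nu T^2+o(1)w(t),\qquad T^+(t)=T^+(s)+\int_s^t\nu(T^+)^2+o(1)w(t).\tag{4.8}$$
The squares are matrix products. It suffices to prove this for $s=0$, using Itô's formula and (3.10).

The terms quadratic in $d\xi$ are
$$\sum_c\mathfrak s_c(G_{ac}^*G_{ac},G_{cb}G_{cb}^*)\quad\text{and}\quad\sum_c\mathfrak s_c(G_{ca}G_{ac},G_{cb}G_{bc}).$$
They equal $\nu(T^2)_{ab}$ and $\nu((T^+)^2)_{ab}$ up to $O(\delta w_{ab})$. The term $DG+GD$ also contributes $O(\delta w_{ab})$. These bounds use only Cauchy–Schwarz for traces and $T\le Cw$, so they contain no factor of $K$.

All other drift terms are at most $\varepsilon(t)w_{ab}$, by Lemma 7. The martingale terms have quadratic variation rate at most $K^Cn^{-2}w_{ab}^2$, by (3.6), (3.9) and Lemma 2(a). Lemma 2(b) and (2.2) now prove (4.8).

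In particular,
$$|T^+_{ab}|\le\big(\tfrac\theta4+C\theta^2+o(1)\big)w_{ab}<\theta w_{ab}.$$
Only the condition on $T-\Theta$ remains.

## 5. The electrical network

We prove in this section that w.h.p.
$$\nu\|T-\Theta\|_{\ell^2\to\ell^2}=o(1).\tag{5.1}$$

Since $\gamma$ is balanced, $(f,\mathcal Lf)=\frac12\sum_{a,b}\gamma_{ab}(f_a-f_b)^2$. For small $\theta$, (3.4) and Lemma 2(c) give
$$(f,\mathcal Lf)\asymp\mathcal N(f),\qquad\|\mathcal L\|\le C\nu.\tag{5.2}$$
Define the dual norm $\|h\|_-=\sup\{(f,h):\mathcal N(f)\le1\}$.

**Lemma 8.** *We have*
$$d\mathcal L=\big(-\nu^{-1}\mathcal L^2+\mathcal L\mathcal Y+\mathcal X^{\mathsf T}\mathcal L+\mathcal R\big)dt+\sum_i\mathcal L_i\,d\mathsf b_i,$$
*where*
$$|(f,\mathcal Rh)|\le\varepsilon(t)\,\mathcal N(f)^{1/2}\mathcal N(h)^{1/2},\tag{5.3}$$
$$\sum_i\big(\|\mathcal L_ih\|_-^2+\|\mathcal L_i^{\mathsf T}h\|_-^2\big)\le K^Cn^{-2}\mathcal N(h).\tag{5.4}$$
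*On the event (4.1), also*
$$\|\mathcal Xh\|^2+\|\mathcal Yh\|^2\le o(1)\,\nu^{-1}\mathcal N(h).\tag{5.5}$$

*Proof.* In the original frame,
$$\gamma_{ab}=\langle(\operatorname{Im}Z_a)M_{ab}(\operatorname{Im}Z_b)M_{ab}^*\rangle.$$
This is a smooth function of the block-diagonal matrix $V-Z$. By the Ward identity, it is balanced for every value of that matrix. Hence **all its derivatives in block-diagonal directions are balanced**. For a balanced kernel $\gamma'$ and any site $e$,
$$\sum_{a,b}\gamma'_{ab}f_a(h_a-h_b)=\sum_{a,b}\gamma'_{ab}(f_a-f_e)(h_a-h_b).\tag{5.6}$$
We apply Itô's formula, using (3.8), to
$$(f,\mathcal Lh)=\langle fh\,(\operatorname{Im}Z)(\operatorname{Im}M)\rangle-\langle f(\operatorname{Im}Z)M\,h(\operatorname{Im}Z)M^*\rangle.$$

*The principal drift.* First keep only $d\xi+\mathcal S[G]dt$ in (3.8). Then $M$ has no drift, and $\operatorname{Im}Z$ has drift $-\Phi\mathcal S[\operatorname{Im}G]\Phi^*$. Put $X_c=(G^*f\Gamma G)_{cc}$ and $X_c'=(Gh\Gamma G^*)_{cc}$. The drift of $(f,\mathcal Lh)$ is
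$$\sum_c\big[-f_ch_c\mathfrak s_c(R_c,R_c)+f_c\mathfrak s_c(R_c,X_c')+h_c\mathfrak s_c(X_c,R_c)-\mathfrak s_c(X_c,X_c')\big],$$
which factors as
$$-\sum_c\mathfrak s_c(X_c-f_cR_c,\ X_c'-h_cR_c).$$
By (3.2),
$$X_c-f_cR_c=\sum_a\Gamma_a(f_a-f_c)G_{ac}^*G_{ac},\qquad X_c'-h_cR_c=\sum_b\Gamma_b(h_b-h_c)G_{cb}G_{cb}^*.$$
Their normalized traces are $-(\mathcal L^{\mathsf T}f)_c/\Gamma_c$ and $-(\mathcal Lh)_c/\Gamma_c$. Inserting the definition of $\mathfrak s_c$ gives the first three terms in the lemma, with
$$(\mathcal Xf)_c=\frac\mu{\Gamma_c}\langle D_c(X_c-f_cR_c)\rangle,$$
$$(\mathcal Yh)_c=\frac\mu{\Gamma_c}\langle D_c(X_c'-h_cR_c)\rangle+\Big(\frac1\nu-\frac\nu{\Gamma_c^2}\Big)(\mathcal Lh)_c.$$
On (4.1), both $|(\mathcal Xh)_c|$ and $|(\mathcal Yh)_c|$ are at most $o(1)\,\nu\sum_bw_{cb}|h_b-h_c|$. Cauchy–Schwarz gives (5.5).

*The remaining drift.* It has two kinds of terms.

- First derivatives of $\gamma$ at a site $c$, in a direction of norm at most $\nu\varepsilon(t)$ in the moving frame.
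- Second derivatives at sites $c,e$, contracted with covariations involving $\mu\zeta$ or $\mu\bar\zeta$. By (3.9), these covariations have size at most $K^Cn^{-2}\nu^2(1+w_{ce})$.

For each fixed $c$ the resulting kernel is balanced, so we may use (5.6) with reference site $c$.

A derivative either inserts a new vertex into a resolvent factor of $\gamma_{ab}$, or hits $\operatorname{Im}Z_a$ or $\operatorname{Im}Z_b$. In the latter case its site is identified with $a$ or $b$. Each term is therefore a trace around a connected loop with at most four edges. Each vertex carries a factor $O(\nu)$, and each edge a factor at most $(Kw)^{1/2}$. There is an overall factor $\varepsilon(t)$, and possibly one factor $1+w_{ce}$.

The product of the spatial weights in such a term is at most
$$C\Big(1+\sum x^{-3/4}\Big)\exp\big(-\tfrac12\max\sqrt x\big),$$
where the sum and the maximum run over pairs of vertices. By (2.1), summing out all vertices but two leaves at most $\varepsilon(t)\nu^2k$, evaluated at the remaining pair. Cauchy–Schwarz applied to $|f_a-f_c||h_a-h_b|$ proves (5.3). Terms in which $c$ is identified with $a$ vanish.

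*The martingale.* Split each $\mathcal L_i$ into the parts coming from $d\zeta^{\rm m}$ and from $d\xi$.

For the first part, write $d\zeta_c^{\rm m}=\sum_i\zeta_c^i\,d\mathsf b_i$. Repeat the preceding argument for first derivatives, with overall factor $K^C|\zeta_c^i|$. In Cauchy–Schwarz, keep $|\zeta_c^i|^2$ in the factor containing $h$. Since $\sum_i|\zeta_c^i|^2\le K^Cn^{-2}$, this part satisfies (5.4).

For the second part, each $\mathsf b_i$ belongs to one site $c$. By (3.6), the corresponding balanced kernels $\gamma^i$ satisfy
$$\sum_{i\text{ at }c}|\gamma^i_{ab}|^2\le K^Cn^{-2}\nu^5w_{ac}w_{cb}w_{ab}.$$
Put $\pi_{ab}=e^{-\sqrt{x_{ab}}/2}$. Then $\nu\sum_e\pi_{ec}\asymp1$ and $\pi_{ac}\pi_{ec}\le k_{ae}$. Average (5.6) over $e$ with weights proportional to $\pi_{ec}$. By Cauchy–Schwarz, the square of (5.6) for $\gamma^i$ is at most
$$C\Big(\nu^3\sum_{a,b,e}\pi_{ac}\pi_{bc}\pi_{ec}(f_a-f_e)^2\Big)\Big(\sum_{a,b}\frac{|\gamma^i_{ab}|^2(h_a-h_b)^2}{\nu^2\pi_{ac}\pi_{bc}}\Big).$$
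The first bracket is at most $C\mathcal N(f)$. The second, summed over all $i$, is at most $K^Cn^{-2}\mathcal N(h)$, because
$$\nu\sum_c\frac{w_{ac}w_{bc}}{\pi_{ac}\pi_{bc}}\le C.$$
Finally, $\mathcal L_i^{\mathsf T}$ is the Laplacian of the transposed kernel, so the same proof applies to it. $\square$

*Proof of (5.1).* Fix $\sigma\le t_*$. For $t\le\min(\sigma,\mathfrak t)$ put
$$\alpha=\nu_\sigma^{-1}-\nu_t^{-1},\qquad Q=(I+\alpha\mathcal L)^{-1},\qquad\mathcal J=\mathcal LQ.$$
The matrix $\mathcal J$ is constant under the exact Riccati equation $\dot{\mathcal L}=-\mathcal L^2/\nu$.

For $f=Qh$ we have $\|f\|^2+\alpha(f,\mathcal Lf)=(f,h)$. Hence $\|Q\|\le1$. By (5.2) and Lemma 2(c), also $\mathcal N(f)\le C\nu_\sigma(f,h)$. It follows that
$$\mathcal N(Qh)\le C\nu_\sigma\|h\|^2,\qquad\|Qh\|^2\le C\nu_\sigma\|h\|_-^2,\qquad\alpha|(h',Qh)|\le C\|h'\|_-\|h\|_-.\tag{5.7}$$
The same bounds hold for $Q^{\mathsf T}$. Since $\alpha\mathcal J=I-Q$ and $\|\mathcal J\|\le C\nu_t$, we also have $\|\mathcal J\|\le C\nu_\sigma$.

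Itô's formula and Lemma 8 give
$$d\mathcal J=\Big(\mathcal J\mathcal YQ+Q\mathcal X^{\mathsf T}\mathcal J+Q\mathcal RQ-\alpha\sum_iQ\mathcal L_iQ\mathcal L_iQ\Big)dt+\sum_iQ\mathcal L_iQ\,d\mathsf b_i.$$
By (5.3)–(5.5) and (5.7), the drift has norm at most
$$\nu_\sigma\big(o(1)e^{-(\sigma-t)/2}+\varepsilon(t)\big).$$
Its integral is $o(1)\nu_\sigma$, by (3.7). Moreover,
$$\sum_i\|Q\mathcal L_iQh\|^2\le K^Cn^{-2}\nu_\sigma^2\|h\|^2,$$
and likewise for the transposes. By (2.2), the martingale part has norm at most $K^C\nu_\sigma(\log N)/n=o(1)\nu_\sigma$ w.h.p.

At $t=0$ put $\bar Q=(I+\alpha\bar{\mathcal L}(0))^{-1}$. It also satisfies (5.7), and $\bar{\mathcal L}(0)\bar Q=\bar{\mathcal L}(\sigma)$. Therefore
$$\mathcal J(0)-\bar{\mathcal L}(\sigma)=Q\big(\mathcal L(0)-\bar{\mathcal L}(0)\big)\bar Q,$$
which has norm $o(1)\nu_\sigma$ by Lemma 4.

Thus w.h.p. $\|\mathcal J(t)-\bar{\mathcal L}(\sigma)\|\le o(1)\nu_\sigma$, for all $\sigma$ in a grid of mesh $1/N$ and all $t\le\min(\sigma,\mathfrak t)$. Given $t$, choose $\sigma\in[t,t+1/N]$. Then $\mathcal J-\mathcal L=-\alpha\mathcal L\mathcal J=O(\nu/N)$, so
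$$\|\mathcal L(t)-\bar{\mathcal L}(t)\|\le o(1)\nu.$$
By (4.1), $\mathcal L=\Gamma\rho-\Gamma T\Gamma=\nu-\nu^2T+o(1)\nu$ in norm. This proves (5.1). $\square$

## 6. End of the proof of Proposition 6

Fix $a$, and let $z_t$ be row $a$ of $T-\Theta$ at time $t$. We first show that
$$\nu_t\|z_t\|^2=o(1).\tag{6.1}$$

Fix a large $s_0$ and put $s=\max(t-s_0,0)$. Write
$$T^2-\Theta^2=(T-\Theta)\Theta+T(T-\Theta).$$
Rows of $T$ and of $w$ have norm at most $C\nu^{-1/2}$. By (4.8) and (5.1), on $[s,t]$ the row $z$ solves the integral form of $\dot z=\nu z\Theta$, up to an error of norm $(1+s_0)o(1)\nu_t^{-1/2}$. Since $\|\nu\Theta\|\le1$, Gronwall's lemma gives
$$\big\|z_t-z_s\big(I+(\nu_s-\nu_t)\Theta(t)\big)\big\|\le C(s_0)\,o(1)\,\nu_t^{-1/2}.$$
If $s=0$, Lemma 4 gives $\nu_t\|z_t\|^2\le C(s_0)o(1)$.

Otherwise $\nu_t=e^{-s_0}\nu_s$, and $\nu_t\|z_s\|^2\le Ce^{-s_0}$. By (3.2) and (4.1), the entries of $\nu_sz_s$ sum to $o(1)$. Since $|z_s(b)|\le w_{ab}(s)$, its Fourier transform satisfies
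$$|\nu_s\hat z_s(\mathbf p)|^2\le o(1)+C\min\big(1,|\mathbf p|^2/\nu_s\big)\le o(1)+C|\mathbf p|\nu_s^{-1/2}.$$
Plancherel's identity and $\nu_t\ge L^{-2}$ give
$$\nu_t\|\nu_sz_s\Theta(t)\|^2\le\frac{\nu_t}{L^2}\sum_{\mathbf p}\frac{o(1)+C|\mathbf p|\nu_s^{-1/2}}{(\nu_t+c|\mathbf p|^2)^2}\le o(1)+Ce^{-s_0/2}.$$
As $s_0$ was arbitrary, (6.1) follows. The same argument applies to columns.

By Cauchy–Schwarz, $\nu|(T^2-\Theta^2)_{ab}|=o(1)$. This quantity is also at most $Cw_{ab}$, by Lemma 2(a). Equation (4.8), Lemma 4 and Lemma 2(b) now yield
$$|T_{ab}-\Theta_{ab}|(t)\le o(1)w_{ab}(t)+C\int_0^t\min\big(w_{ab}(s),o(1)\big)ds\le o(1)w_{ab}(t).$$

Together with Section 4, this shows that w.h.p. all inequalities in (3.4) are strict at time $\mathfrak t$. By continuity, none of them ever fails. $\square$

## 7. The initial data: proof of Lemma 4

W.h.p. all blocks of $H^0$ have norm at most $3$. On this event, the Combes–Thomas estimate gives
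$$\|((H^0-E-u-Z)^{-1})_{ab}\|\le C_0(1+u)^{-1}e^{-c_0|a-b|}\tag{7.1}$$
for $u\ge0$ and all block-scalar $Z$ with $\|Z-\beta m\|\le\beta y/2$.

**The global law.** Let $M^0=(H^0-E-\beta m)^{-1}$. A normalized trace of a fixed number of resolvent blocks is $C_0n^{-1/2}$-Lipschitz in the Hilbert–Schmidt norm of $H^0$. By Gaussian concentration, it deviates from its mean by more than $s$ with probability at most $2e^{-c_0n^2s^2}$.

The number $m_n=\mathbb E\langle M^0_{aa}\rangle$ does not depend on $a$. Gaussian integration by parts gives
$$(1-\beta)m_n^2+(E+\beta m)m_n+1=O(C_0/n).$$
The exact roots are $m$ and $\bar m/(1-\beta)$. Since $\operatorname{Im}m_n>0$, we get $m_n=m+o(1)$.

Let $(M',m')$ be $(M^0,m)$ or $((M^0)^*,\bar m)$, and put $U_{ab}=\mathbb E\langle P_aM^0P_bM'\rangle$. Integration by parts in the same way gives
$$U-mm'S^0U=mm'I+o(1)$$
entrywise. The inverse of $I-mm'S^0$ has norm at most $1/\beta$ on $\ell^\infty$. Hence w.h.p. the kernels $T,T^+$ formed from $M^0/y$ satisfy
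$$T=\Theta+o(1),\qquad T^+=y^{-2}m^2(I-m^2S^0)^{-1}+o(1)\tag{7.2}$$
entrywise. All these kernels decay exponentially, so the errors are also $o(1)w$.

The spectrum of $S^0$ lies in $[1-8\lambda-\beta,1]$. Its distance from $m^{-2}$ is at least $c$, uniformly for small $\nu_0$. So the limiting $T^+$ in (7.2) is bounded by
$$Ce^{-c|a-b|}\le C\nu_0^{1/8}w_{ab}\le\tfrac\theta8w_{ab},$$
once $\nu_0$ is small.

**Solving (3.1).** The map $g\mapsto(\langle G_{aa}\rangle)_a$ moves the constant vector $m/y$ by $o(1)$ in $\ell^\infty$. Its derivative there is $\mu T^+$, of norm at most $C\nu_0+o(1)\le1/4$. By (7.1), its second derivative is bounded by $C_0$ nearby. It is thus a contraction of a small ball, with fixed point $g=m/y+o(1)$. By (7.1) and the resolvent identity, (7.2) persists at the fixed point. This proves the entrywise claims.

**The form bound.** The symmetric part of $\mathcal L-\bar{\mathcal L}$ has the bilinear form
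$$\tfrac12\sum_{a,b}(\gamma_{ab}-\nu^2\Theta_{ab})(f_a-f_b)(h_a-h_b),$$
which satisfies the required bound.

For the antisymmetric part, replace $Z$ by $Z+u$, and let $\gamma^e(u)$ be the derivative of $\gamma$ with respect to $\operatorname{Re}Z_e$. This kernel is balanced. Since $\gamma\to0$ as $u\to\infty$,
$$\gamma_{ba}-\gamma_{ab}=\sum_ej^e_{ab},\qquad j^e_{ab}=\int_0^\infty\big(\gamma^e_{ab}(u)-\gamma^e_{ba}(u)\big)du.$$
Each $j^e$ has zero row and column sums. Therefore
$$(f,\mathcal Lh)-(h,\mathcal Lf)=\sum_{e,a,b}j^e_{ab}(f_a-f_e)(h_b-h_e).$$
By (7.1), the integrand defining $j^e_{ab}$ is at most
$$C_0(1+u)^{-3}e^{-c_0(|a-e|+|b-e|)}.$$
By Cauchy–Schwarz, it thus suffices to prove $\max|j^e_{ab}|=o(1)$.

Replacing $Z$ by the constant $\beta m$ changes $j^e_{ab}$ by $o(1)$. After this replacement, transposing $H^0$ preserves its law and exchanges $\gamma^e_{ab}$ with $\gamma^e_{ba}$. So the integrand has mean zero. Gaussian concentration makes its integral over any fixed interval $[0,u_0]$ equal to $o(1)$ w.h.p. The remaining integral is at most $C_0u_0^{-2}$, and $u_0$ is arbitrary. $\square$

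## 8. The real symmetric case

Take the $B_a$ real. Then $V,\Phi,D$ are real and $G^{\mathsf T}=G$. Lemma 5 holds with both variances in its proof doubled, and (3.6) is unchanged. In Lemma 4, integration by parts produces additional errors $O(C_0/n)$, and $\gamma$ is symmetric. In the proof of Theorem 1 we use Haar orthogonal matrices.

The substantial change is an extra contraction. For an $n\times n$ matrix $X$,
$$d\xi_c\,X\,d\xi_c=\Big(A_c\langle X\rangle+\langle A_cX\rangle+\frac{A_cX^{\mathsf T}+X^{\mathsf T}A_c}n\Big)dt.\tag{8.1}$$
The conditions (3.4) do not bound $\operatorname{Re}G_{cc}$ uniformly in time, so we need a counterterm. Replace $Z$ by
$$Z=\Phi\big(i\eta+\mu g+\mu F/n\big)\Phi^{\mathsf T},$$
where $F$ is real symmetric and block diagonal, $F(0)=0$, and
$$\dot F_c=-\tfrac12(D_cF_c+F_cD_c)+\Delta_c,\qquad\Delta_c=\operatorname{Re}G_{cc}-F_c.$$
This leaves (3.2) unchanged, and the counterterm vanishes at $t_*$. Add the condition $\|\Delta_c\|<K$ to (3.4).

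The bracket in (3.8) gains the drift $(AF+FA-\mu\Delta)/n$. Combined with (8.1), this adds $G\Xi G\,dt$ to $\Phi^{\mathsf T}dM\,\Phi$, where
$$\Xi_c=\frac1n\big(A_c(\Delta_c+iR_c)+(\Delta_c+iR_c)A_c+\mu\Delta_c\big),\qquad\|\Xi_c\|\le\frac{CK\nu}n.$$
This term fits the error $\varepsilon(t)$. The formula for $d[\xi_c,\zeta_e]$ gains transposed terms of the same size as before. So Lemma 7 and Steps 1–3 hold unchanged.

The new bootstrap condition also closes. By (3.10),
$$d\Delta_c=-\Delta_c\,dt-\tfrac12(D_c\Delta_c+\Delta_cD_c)dt+\operatorname{Re}(dY_{cc}+\mathcal F_{cc}dt).$$
By Step 2, the last term has increments $O(\sqrt K)$ on unit intervals. Variation of constants and integration by parts give
$$\|\Delta_c\|\le C_0+C\sqrt K+\delta K<K.$$

In Step 4, the extra contraction contributes at most
$$K^Cn^{-1}\nu\sum_cw_{ac}w_{cb}\le\varepsilon(t)w_{ab}.$$
So (4.8) still holds.

Finally, in Lemma 8 the additional drift of $\gamma_{ab}$ coming from site $c$ is
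$$\Gamma_a\Gamma_b\Big(2\operatorname{Re}\langle G_{ac}\Xi_cG_{cb}G_{ab}^*\rangle+\frac1n\big\langle G_{ac}^*G_{ac}(A_cX^{\mathsf T}+X^{\mathsf T}A_c)\big\rangle\Big),\qquad X=G_{cb}G_{cb}^*.$$
This kernel is the derivative of $\gamma$ along the counterterm drift at $c$, plus the difference of the real and complex Itô operators at $c$ applied to $\gamma$. It is therefore balanced. Its terms are connected loops with at most four edges, a factor $O(\nu)$ for each of $a,b,c$, and an overall factor $K^C/n$. The proof of (5.3) applies, so this drift can be included in $\mathcal R$.

The rest of Sections 5 and 6 is unchanged. This proves Proposition 6, and hence Theorem 1, in the real case. $\square$
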